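\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\one}{\mathbf{1}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\col}{\operatorname{col}}
\newcommand{\ramp}{\operatorname{ramp}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}

\title{Deterministic Approximation of Nonnegative Matrix Powers\\ in Nearly Logarithmic Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the powers of an arbitrary nonnegative matrix can be approximated deterministically in nearly logarithmic space, provided they are polynomially bounded. If $A$ has bit length $N$ and its first $r$ powers have row sums at most $\kappa$, our algorithm finds $A^r$ to within $\epsilon$ in space $O(\ell\log\ell)$, where $\ell=\log(N\kappa r/\epsilon)$. For polynomial parameters this is $O(\log N\cdot\log\log N)$, compared with $O(\log^2N)$ for repeated squaring. In the same space we obtain inverse-polynomial approximations to the spectral radius of any undirected graph, to its number of walks of any polynomial length, and to the inverse of any well-conditioned $M$-matrix.

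Small-space algorithms for random walks, including the recent proof that $\mathbf{L}=\mathbf{BPL}$, need a normalization that makes the matrix substochastic. Our algorithm is not given one, and rescales the matrix as it goes. Its main tool is a general method for evaluating a long sequence of thresholded matrix products with little extra space per product.
\end{abstract}

\section{Introduction}

Estimating an entry of a high power of a matrix is the central task of space-bounded derandomization. For stochastic matrices this task captures randomized logspace, and a long line of work has reduced its deterministic space complexity from the $O(\log^2N)$ of repeated squaring. Saks and Zhou \cite{SZ} achieved $O(\log^{3/2}N)$, which Hoza \cite{Hoza} improved slightly. Murtagh, Reingold, Sidford, and Vadhan \cite{MRSV} spectrally approximated random walks on undirected graphs in nearly logarithmic space. Ahmadinejad et al.\ \cite{AKM} obtained inverse-polynomial accuracy on Eulerian graphs in space $O(\log N\cdot\log\log N)$. A recent preprint of OpenAI \cite{OpenAI} proves $\mathbf{L}=\mathbf{BPL}$, reaching $O(\log N)$ for all stochastic matrices.

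Each of these algorithms starts out knowing a positive vector $s$ with $As\le s$. It is the all-ones vector $\one$ for a row-stochastic matrix, and $D^{1/2}\one$ for the normalized adjacency matrices of \cite{MRSV}, where $D$ is the degree matrix. For most nonnegative matrices, finding such a vector is itself the problem. This is already so for the plain adjacency matrix of an irregular undirected graph, whose powers count walks. In this paper we remove the need to know $s$.

\begin{definition}
Let $G$ be an undirected graph with nonnegative rational weights and adjacency matrix $A$. Its \emph{spectral radius} $\rho(A)$ is the largest eigenvalue of $A$. Its \emph{number of walks} of length $r$ is $\one^TA^r\one$.
\end{definition}

\begin{theorem}\label{thm:graph}
Given such a graph, of bit length $N$, and $\epsilon\in(0,1)$, its spectral radius can be approximated within a factor $1\pm\epsilon$ in deterministic space $O(\ell\log\ell)$, where $\ell=\log(N/\epsilon)$. The same holds for its number of walks of length $r$, with $\ell=\log(Nr/\epsilon)$.
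\end{theorem}

Theorem~\ref{thm:graph} is a consequence of a result that assumes no symmetry. Write $\|A\|_\infty$ for the largest absolute row sum of $A$.

\begin{theorem}[Main result]\label{thm:main}
Let $A$ be a nonnegative rational square matrix of bit length $N$, let $r,\kappa$ be positive integers, and let $\epsilon\in(0,1)$. Put $\ell=\log(N\kappa r/\epsilon)$. A deterministic algorithm, given these inputs, halts using space $O(\ell\log\ell)$. If $\|A^j\|_\infty\le\kappa$ for all $j\le r$, it outputs every entry of $A^r$ with additive error at most $\epsilon$.
\end{theorem}

When $\kappa,r,1/\epsilon\le\poly(N)$, the space is $O(\log N\cdot\log\log N)$. To our knowledge the best earlier classical bound for either theorem in this regime was $O(\log^2N)$, even with randomness. The natural randomized process is a branching walk, and a logspace machine cannot store its population. Even for $0/1$ matrices, the best published bound for deciding whether an entry is nonzero is $O(\log^2N/\log\log N)$; see \cite{AL,AE}. For signed matrices with polynomially bounded powers, the problem is complete for the promise version of quantum logspace \cite{TS,FR}. Theorem~\ref{thm:main} limits the quantum space advantage on nonnegative matrices to a factor $O(\log\log N)$. It also gives small-space counterparts of the $M$-matrix algorithms developed for sequential time in \cite{AJSS} and for parallel computation in \cite{LST}.

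Some dependence on $\kappa$ is to be expected, since otherwise the theorem would decide directed connectivity in nearly logarithmic space. We do not remove the factor $\log\ell$, so for substochastic matrices the bound of \cite{OpenAI} is better.

We reduce powering to inverting $I-A$ for a triangular $A$. We then repeatedly replace $I-A$ by $(I+U)(I-A)$ so as to shrink the entries of $A$. There are three obstacles.
\begin{enumerate}
\item Row sums can grow, and then the entries need not shrink. We use the growth of a row as a certificate that the corresponding entry of the unknown vector $(I-A)^{-1}\one$ is large, and rescale the row. The certificates limit the total amount of rescaling.
\item A step can afford to look only at large entries, and only in rows and columns that contain few of them. But small entries may hide an enormous total weight. We maintain \emph{sketches} of the matrix at many precisions. A sketch with $k$ bits of precision is expensive, but it is first needed about $k$ steps later, and the delay absorbs the expense.
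\item There are $\Theta(\ell)$ nested matrix products, so we cannot store a summation index, or a fresh sample, for each. We evaluate all of them with one set of three samples. An iteration on an expander removes the sampling error while keeping all intermediate matrices sparse.
\end{enumerate}

Several ideas come from \cite{OpenAI}: the correction $(I+U)(I-A)$, the cutoff iteration that defines $U$ and its factorial bound, the special treatment of heavy columns, and the use of shared vertex samples whose errors are averaged at increasing accuracy. That proof relies on all row sums being at most one. The certified rescaling and the delayed sketches are what allow us to drop this assumption. Lemma~\ref{lem:average} is a short substitute for its estimator, at the price of the factor $\log\ell$. We use no theorem of \cite{OpenAI} as a black box. Our space analysis composes rotation maps in place, as in \cite{Reingold,RV,MRSV}.

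\section{Preliminaries}

\subsection{Nonnegative Matrices}

Inequalities, $\min$, $\max$, and $u_+=\max(u,0)$ are applied entrywise. So are products and quotients of vectors. Logarithms have base $2$. Size parameters $K$ and thresholds are powers of two.

\begin{definition}
A \emph{measure} on a finite ordered set $V$ is a vector $\mu\in(0,1]^V$. Write $\mu(Q)=\sum_{v\in Q}\mu(v)$ and $J_\mu=\one\mu^T$. The \emph{kernel} of a matrix $X$ is the array $X(x,y)/\mu(y)$, and its \emph{column sums} are
\[
\col_\mu(X)(y)=\sum_x\mu(x)X(x,y)/\mu(y).
\]
The matrix $X$ is \emph{$K$-tame} for $\mu$ if $0\le X\le KJ_\mu$ and the support of each row and of each column has measure at most $K$. A vector is $K$-tame if its entries lie in $[0,K]$.
\end{definition}

If each $v$ is sampled with probability $\mu(v)$, a row of a $K$-tame matrix retains at most $K$ nonzero entries in expectation. The following facts are immediate from the definition and Markov's inequality.

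\begin{proposition}\label{prop:tame}
Let $X\ge0$.
\begin{enumerate}
\item If $X$ is $K$-tame, its row and column sums are at most $K^2$.
\item If its row and column sums are at most $K$, then $XJ_\mu\le KJ_\mu$ and $J_\mu X\le KJ_\mu$. If also $X\le KJ_\mu$, then $(X-J_\mu/K)_+$ is $K^2$-tame.
\item If $W,X,Y$ are $K$-tame, then $(W+XY-J_\mu/K)_+$ is $K^{O(1)}$-tame.
\end{enumerate}
\end{proposition}

\subsection{Space Bounded Computation}

Space is measured on the work tapes. When algorithms are composed, intermediate outputs are recomputed bit by bit and the space bounds add. Iterated sums, iterated products, and quotients of integers are computable in space logarithmic in the input length \cite{HAB}.

Fix a sufficiently large even integer $L$ with $|V|\le2^{L/2}$, and let $\Omega=\{0,1\}^L$. For a function $\psi:V\to\Omega$ and $\sigma\in\Omega$, let $d(v,\sigma)$ be the length of the longest common prefix of $\psi(v)$ and $\sigma$. We use a variant of the hash functions of Celis, Reingold, Segev, and Wieder \cite{CRSW}. The proof is in Appendix~\ref{app:hash}.

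\begin{lemma}\label{lem:hash}
There is a random function $\psi$ with a seed of $O(L\log L)$ bits, computable from the seed in space $O(L)$, with the following property. For all $0\le b\le L$, all $Q\subseteq V$ with $|Q|\le2^b$, and all $\sigma\in\Omega$,
\[
\Pr\big[\,|\{v\in Q:d(v,\sigma)\ge b\}|>L^6\,\big]\le2^{-3L}.
\]
\end{lemma}

We also use, for each $K$, a regular undirected graph on $\Omega$ whose second singular value is at most $1/(2K)$ and whose degree is a power of two bounded by $K^{O(1)}$. Powers of the lazy Gabber--Galil graph \cite{GG} have these properties. A step in this graph, together with the label of the reverse step, is computable in space $O(L+\log K)$.

\subsection{Tables and Rotation Maps}

\begin{definition}
A \emph{table} $F$ assigns a nonnegative $V\times V$ matrix $F(\omega)$ to each $\omega=(\omega_1,\omega_2,\omega_3)\in\Omega^3$. It is \emph{$K$-sparse} if all entries are at most $K$ and each $F(\omega)$ has at most $K$ nonzero entries in each row and column. We write $\|F\|$ for the unnormalized Euclidean norm of all its entries.
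\end{definition}

Our machine holds the seed of $\psi$, a single \emph{cursor} $(\omega,v)\in\Omega^3\times V$, and a stack. It also has $O(L)$ bits of scratch space, shared by all computations that make no recursive call. The next definition is a weighted form of the rotation maps of \cite{RVW}.

\begin{definition}
A \emph{rotation procedure} for a table $F$ receives a direction (row or column) and an index $i$. These name the $i$th nonzero entry in row or column $v$ of $F(\omega)$. The procedure reports if there is no such entry. Otherwise it either returns a requested bit of the entry, or \emph{moves} across it. A move replaces $v$ by the other coordinate of the entry and returns the index of the entry in the opposite direction. Apart from this, the cursor is restored. The \emph{cost} of the procedure is the stack space it uses. The zero table has cost $0$.
\end{definition}

\section{Tame Programs and Their Evaluation}

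\begin{definition}
A \emph{tame program} is a sequence of instructions. Each creates a measure, or else a vector or matrix \emph{attached} to an earlier measure. Each vector and matrix has a declared bound for which it is tame. Each instruction has a parameter $K\ge2$, at least the declared bounds of its operands and result. In instructions 2--5 everything is attached to the same $\mu$.
\begin{enumerate}
\item \emph{Input:} a measure, or a matrix attached to an input measure.
\item \emph{Formula:} apply a constant-size formula entrywise to vectors, or to kernels of matrices. It may use $+,-,\times,\min,\max$, the map $u\mapsto1/\max(u,1/K)$, and powers of two in $[1/K,K]$. For matrices it must vanish when all its arguments do.
\item \emph{Scaling:} $\diag(f)X$ or $X\diag(f)$.
\item \emph{Sums:} $X\one$ or $\col_\mu(X)$.
\item \emph{Truncated product:} $(W+XY-\eta J_\mu)_+$, where $1/K\le\eta\le1$.
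\item \emph{New measure:} $\gamma\mu$, where the vector $\gamma$ is attached to $\mu$ and $1/K\le\gamma\le K$.
\item \emph{Transfer:} given measures with $1/K\le\mu'/\mu\le K$, and a vector $f$ or matrix $X$ attached to $\mu$, attach $f$ or $X\diag(\mu'/\mu)$ to $\mu'$. (The kernel is unchanged.)
\end{enumerate}
An instruction has \emph{weight} $\log(KL)$. The \emph{depth} of an object is the largest total weight of a chain of dependent instructions leading to it.
\end{definition}

\begin{theorem}\label{thm:eval}
Suppose a tame program has at most $L^4$ instructions, all parameters are at most $2^L$, and all measures take values in $[2^{1-L},1]$. Suppose its instructions, and its inputs to $\poly(L)$ bits, are computable in space $O(L)$. Then each kernel entry of a matrix of depth $\Delta$ can be computed to within $2^{-L}$ in deterministic space $O(\Delta+L\log L)$. The algorithm halts within this space even if the promised bounds on the objects are false.
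\end{theorem}

Throughout this section let $\tau=L^6$, and take all sparsity parameters to be at least $L^{12}$. Entries of computed tables will be dyadic numbers with $O(\tau)$ bits. Thus the name of a table, and the position of a bit in an entry or a vertex, fit in $O(\log K)$ bits.

\subsection{Local Operations}

For an integer $j$, let $\pi_j(x,\sigma)$ be obtained by overwriting at most $|j|+1$ consecutive bits of $\sigma$ so that $d(x,\sigma)$ changes to $d(x,\sigma)+j$, clipped to $[0,L]$. The \emph{local operations} on $K$-sparse tables are the following.
\begin{enumerate}
\item[(a)] An entrywise formula that is nonnegative and vanishes at zero, or a sum of at most $K$ tables.
\item[(b)] The tables $F(\omega)G(\omega)$, $F(\omega)^T$, and $\diag(F(\omega)\one)$.
\item[(c)] A permutation of $\omega_1,\omega_2,\omega_3$, or the \emph{shift} by $j$ with $|j|\le\log K+1$. The shifted table has $(x,y)$ entry $F(\pi_j(x,\omega_1),\omega_2,\omega_3)(x,y)$.
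\item[(d)] The average $\cA F$ over the expander neighbors of $\omega_3$.
\item[(e)] Zeroing the entries below a threshold, or all but the $K'$ largest entries of each row, or of each column.
\end{enumerate}

\begin{lemma}\label{lem:local}
If the operands of a local operation are $K$-sparse and have cost at most $c$, then the result is $K^{O(1)}$-sparse and has cost at most $c+O(\log K)$. (Entries are rounded down to $O(\tau)$ bits if necessary.)
\end{lemma}

\begin{proof}
A \emph{route} is a sequence of $O(1)$ actions of four kinds: a move in an operand, a permutation of the coordinates of $\omega$, an expander step on $\omega_3$, and the addition modulo $2$ to $\omega_1$ of a pattern confined to $O(\log K)$ consecutive positions. A route has a description of $O(\log K)$ bits. Following it produces a description of the reverse route.

Consider row or column $v$ of the result at $\omega$. For each operation in (a)--(d), a list of $K^{O(1)}$ routes reaches all its possibly nonzero positions. Each entry is determined by the operand entries met on the routes that end at that position. For a shift seen from a column, we try every pattern and check at the endpoint $x$ that it is the one prescribed by $\pi_j$. This proves the sparsity bound.

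To read one bit of an endpoint, or of an operand entry, we follow the route, read the bit, and return. So $O(\log K)$ bits of stack give access to the entire list of endpoints and operand entries, a string of length $K^{O(1)}$. The sorted row or column of the result, with a route to each nonzero entry, is a logspace function of this string. Computing it takes $O(\log K)$ further bits of stack. For (e), we can also walk to the other end of an entry and find its rank there.

To move across an entry, follow its route and keep the reverse route. Then list the entries in the opposite direction, and return the index of the one whose endpoint equals that of the reverse route.
\end{proof}

We will compute only approximations to the tables of interest. Let $c_0\ge1$ be an absolute constant, fixed in Lemma~\ref{lem:average}.

\begin{definition}
A table $F$ has \emph{lag $\Delta\ge0$ at sparsity $K$} if it is $K$-sparse and we have rotation procedures for $K$-sparse tables $F_0=0,F_1,\ldots,F_\tau$ such that $F_t$ has cost at most $c_0t$ and
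\[
\|F_t-F\|\le2^{\Delta-t}.
\]
\end{definition}

We round each $F_t$ down to $2\tau$ fractional bits. This changes it by at most $2^{-\tau}$ in norm, and so increases the lag by at most one.

\begin{lemma}\label{lem:lag}
Suppose the operands have lag $\Delta$ at sparsity $K$. Then the result of an operation in (a)--(c) has lag $\Delta+O(\log K)$ at sparsity $K^{O(1)}$. Moreover, if an operand $F$ is in fact $K'$-sparse for a known $K'\le K$, then it has lag $\Delta+O(\log K)$ at sparsity $K'$.
\end{lemma}

\begin{proof}
On $K$-sparse tables, the operations (a)--(c) send zero to zero and are $K^{O(1)}$-Lipschitz. For products this holds because each $F(\omega)$ has operator norm at most $K^2$. For shifts it holds because each position is read at most $L2^{|j|+1}$ times. To produce approximation $t$, apply the operation to the approximations with index $(t-O(\log K))_+$. Lemma~\ref{lem:local} bounds the cost.

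For the second claim, \emph{prune} each approximation: cap its entries at $K'$, keep the $K'$ largest in each row, and then keep the $K'$ largest in each column. Capping cannot increase the error, and neither can deleting an entry outside the support of $F$. Suppose an entry in the support of $F$ is deleted from a row. Then one of the $K'$ retained entries lies outside that support and is at least as large. Hence the deleted value is at most the norm of the error in that row. There are at most $K'$ such deletions per row, so pruning rows multiplies the error by at most $1+\sqrt{K'}$. The same holds for columns.
\end{proof}

\subsection{Truncated Averages}

Let $\cE F$ be the average of $F$ over all $\omega_3\in\Omega$. This table is usually dense, but its large entries are sparse. We find them by accumulating mass on the expander and discarding small counters, in the spirit of the frequent-items algorithm of Misra and Gries \cite{MG}.

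\begin{lemma}\label{lem:average}
If $F$ has lag $\Delta$ at sparsity $K$ and $1/K\le\eta\le1$, then $(\cE F-\eta)_+$ has lag $\Delta+O(\log K)$ at sparsity $K^{O(1)}$.
\end{lemma}

\begin{proof}
Put $b=\log K$, $\delta=\eta/(8K)$, and $e_i=2^\Delta K^{-i}$. Start with $u_0=0$. For $1\le i\le\tau/b$, so that $i\le K$, define
\[
v_i=\cA u_{i-1}+F_{ib},\qquad
u_i=v_i\text{ with its entries below $\delta$ zeroed},\qquad
G_i=(v_i-u_{i-1}-\eta)_+.
\]
The arithmetic here is exact. It adds only $O(ib)=O(\tau)$ bits to the entries.

\emph{Sparsity and cost.} The entries in any row or column of $u_i$ sum to at most $iK^2$, and the nonzero ones are at least $\delta$. So $u_i$ is $8K^5$-sparse for every $i$. Similarly, $(\cE F-\eta)_+$ is $K^3$-sparse. By Lemma~\ref{lem:local}, computing $u_i$ or $G_i$ from $u_{i-1}$ and $F_{ib}$ adds at most $c_1b$ to the larger of their costs, where $c_1$ is an absolute constant. Take $c_0\ge c_1$. By induction, $u_i$ and $G_i$ have cost at most $c_0(i+1)b$.

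\emph{Error.} Let $\xi_j=F_{jb}-F$ and $z_j=v_j-u_j$. Then $\|F\|\le e_0$, $\|\xi_j\|\le e_j$, and $0\le z_j<\delta$. Unrolling the recurrence gives $u_{i-1}=\sum_{j=1}^{i-1}\cA^{i-1-j}(F+\xi_j-z_j)$. With $\mathcal D_m=(I-\cA)\cA^m$, it follows that
\begin{equation}\label{eq:split}
v_i-u_{i-1}=\cE F+\alpha_i+\beta_i,
\end{equation}
where
\[
\alpha_i=(\cA^{i-1}-\cE)F+\xi_i-\sum_{j=1}^{i-1}\mathcal D_{i-1-j}\,\xi_j,
\qquad
\beta_i=\sum_{j=1}^{i-1}\mathcal D_{i-1-j}\,z_j.
\]
The operator $\mathcal D_m$ has norm at most $2(2K)^{-m}$ on $\ell_2$ and at most $2$ on $\ell_\infty$. Therefore $\|\alpha_i\|\le6e_{i-1}$, and $|\beta_i|\le2K\delta=\eta/4$ entrywise.

Call a position \emph{heavy} if $\cE F>\eta/2$ there. At every other position the desired value is $0$, and \eqref{eq:split} gives $0\le G_i\le|\alpha_i|$.

Suppose $z_j>0$ at a heavy position. Then $v_j-u_{j-1}<\delta\le\eta/8$ there, so \eqref{eq:split} forces $\alpha_j<-\eta/8$. Hence $z_j\le|\alpha_j|$ at all heavy positions. Heaviness does not depend on $\omega_3$, so restriction to the heavy positions commutes with $\cA$. On these positions $\beta_i$ therefore has norm at most
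\[
\sum_{j=1}^{i-1}2(2K)^{-(i-1-j)}\cdot6e_{j-1}\le24e_{i-2}.
\]
Altogether $\|G_i-(\cE F-\eta)_+\|\le30e_{i-2}$. For approximation $t$, take $G_i$ with $i=\lfloor t/b\rfloor-1$, or zero if $i<1$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:eval}}

\paragraph{Sampling.}
Let $\ramp(u)=\min(1,(u-1)_+)$, and define the \emph{mask}
\[
\chi_\mu(v,\sigma)=\ramp\big(\mu(v)2^{d(v,\sigma)}\big).
\]
Write $\mu(v)=(1+a)2^{-b}$ with $0\le a<1$. The mask is $0$, $a$, or $1$ according as $d(v,\sigma)$ is less than, equal to, or greater than $b$. Thus for every $\psi$ and every measure of the program,
\begin{equation}\label{eq:mask}
\mathop{\mathbb E}_{\sigma}\chi_\mu(v,\sigma)=\mu(v)/2,
\qquad\text{and}\qquad
\chi_{2\mu}=1\text{ wherever }\chi_\mu>0.
\end{equation}
We represent a measure $\mu$, and a vector $f$ or matrix $X$ attached to it, by the tables
\begin{gather*}
[\mu](\omega)=\diag(\chi_\mu(\cdot,\omega_1)),\qquad
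[f](\omega)=\diag(\chi_\mu(\cdot,\omega_1)f),\\
{}[X](\omega)(x,y)=\chi_\mu(x,\omega_1)\,\chi_\mu(y,\omega_2)\,X(x,y)/\mu(y).
\end{gather*}

The objects of the program do not depend on $\psi$. Consider the support of a row or column of a $K$-tame matrix. Group its elements by $b=\lfloor\log(1/\mu(v))\rfloor$, and split each group into sets of size at most $2^b$. This can be done with at most $2K+L$ sets in total. A nonzero mask requires $d(v,\sigma)\ge b$.

Apply Lemma~\ref{lem:hash} to all these sets and all $\sigma$. The probability of any failure is at most $L^4\cdot2|V|^2\cdot2^L\cdot2^{-3L}<1/3$. Call the other seeds \emph{good}. For a good seed, the table of every $K$-tame object is $KL^{12}$-sparse. Fix such a seed.

\paragraph{Instructions.}
The tables of the inputs, and the identity table, can be computed directly in scratch space. They have lag $O(L)$. We express every other instruction by a constant-depth composition of operations (a)--(c) and truncated averages.

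Since $2^{1-L}\le\mu\le1$, a shift by $j$ replaces the factor $\chi_\mu(x,\omega_1)$ in any of our tables by $\chi_{2^j\mu}(x,\omega_1)$, even when clipping occurs. After transposing and swapping $\omega_1,\omega_2$, the same applies to the column mask. Write $[f]^+$ and $[X]^+$ for the tables with all masks widened to $\chi_{2\mu}$. To \emph{remask} a table for $\mu$ is to multiply its rows by $\chi_\mu(\cdot,\omega_1)$ and, if it represents a matrix, its columns by $\chi_\mu(\cdot,\omega_2)$. These are products with $[\mu]$, with coordinates permuted as needed.

\begin{itemize}
\item \emph{Formula and scaling.} Operate on the widened tables and remask. By \eqref{eq:mask}, the widened masks equal $1$ wherever the result survives. For a formula we take its positive part, and for vectors we include the factor $[\mu]$ in it so that it vanishes at zero.

\item \emph{Transfer.} Widen the masks to $\chi_{2K\mu}$ and remask for $\mu'$.

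\item \emph{Sums.} Let $F(\omega)=I+2\diag([X](\omega_1,\omega_3,\omega_2)\one)$. By \eqref{eq:mask}, $(\cE F-1)_+=[X\one]$. Column sums are symmetric.

\item \emph{Truncated product.} Let
\[
F(\omega)=[W]^+(\omega)+2\,[X]^+(\omega_1,\omega_3,\omega_2)\,[\mu](\omega_3,\omega_1,\omega_2)\,[Y]^+(\omega_3,\omega_2,\omega_1).
\]
By \eqref{eq:mask}, $\cE F=[W+XY]^+$. Remask $(\cE F-\eta)_+$.

\item \emph{New measure.} Let $u=\mu(x)2^{d(x,\omega_1)}$ and $b=\log K$. Shifts of $[\mu]$ and $[\gamma]$ provide the values $\ramp(2^ju)$ and $\tilde\gamma=\ramp(2Ku)\gamma(x)$. The number
\[
\tilde u=1/K+\sum_{j=-b}^{b}2^{-j}\ramp(2^ju)
\]
is $u$ clipped to $[1/K,2K]$. The required mask $\ramp(\gamma(x)u)$ equals $\ramp(\tilde\gamma\tilde u)$. Indeed, both are $0$ if $u<1/K$, both are $1$ if $u>2K$, and otherwise their arguments agree.
\end{itemize}

After each instruction, prune to the sparsity given by the declared bound of its result. By Lemmas~\ref{lem:lag} and~\ref{lem:average}, an instruction increases the lag by $O(\log(KL))$. So a matrix $X$ of depth $\Delta$ has lag $O(L+\Delta)$.

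\paragraph{Output.}
For some $t=O(L+\Delta)$, which is less than $\tau$, the approximation $[X]_t$ has error at most $2^{-L-1}$ in every entry. Read its $(x,y)$ entry at $\omega=(\psi(x),\psi(y),0^L)$, where both masks are $1$, to $L+1$ fractional bits. Output the median over all seeds, which takes $O(L\log L)$ additional space. The sparsity and cost bounds for the computed tables hold for every seed and every input, because of the pruning. This proves the theorem.\qed

\section{Main Result}

We now prove Theorem~\ref{thm:main} by writing a tame program of depth $O(\ell\log\ell)$.

\subsection{Algorithm Description and Proof Overview}

Fix the constants $m=4096$, $P=2^{2048}$, and $\Lambda=P^3$. We make no attempt to optimize them.

Let $\hat A$ be the matrix with $(r+1)\times(r+1)$ blocks that has $A$ in each block $(j,j+1)$ and zero elsewhere. Let $\hat n$ be its dimension. It is strictly upper triangular, and $A^r$ is the upper right block of $(I-\hat A)^{-1}$. The row sums of this inverse are at most $\hat\kappa=2^{\lceil\log((r+1)\kappa)\rceil}$. Set
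\[
T=\lceil\log(2\hat n\hat\kappa^3/\epsilon)\rceil=O(\ell),\qquad M=\hat\kappa\Lambda^T.
\]
To keep all measures at most one, we replace each index by $M$ copies. Let $V=[\hat n]\times[M]$, ordered lexicographically, and put
\[
A_0((x,i),(y,j))=\hat A(x,y)/M,\qquad\mu_0=\Lambda^{-T}\one,\qquad s_0=(I-A_0)^{-1}\one,\qquad\Phi_t=2^{-t}\hat n\hat\kappa^2.
\]
We define strictly upper triangular matrices $A_t$, measures $\mu_t$, and vectors $s_t$ that satisfy
\begin{equation}\label{eq:inv}
0\le A_t\le J_{\mu_t},\qquad s_t\ge\one,\qquad A_ts_t\le s_t,\qquad\mu_t^Ts_t\le\Phi_t.
\end{equation}
These hold at $t=0$, because $s_0\le\hat\kappa$ and $\mu_0(V)=\hat n\hat\kappa$. At $t=T$ they make $A_T$ negligible. The vectors $s_t$, and the matrices $A_t$ for $t>0$, appear only in the analysis. The program sees $A_t$ through sketches.

\begin{definition}
A \emph{$k$-sketch at time $t$} consists of a matrix $S$ that is $4\Lambda^{2k}$-tame for $\mu_t$ and vectors $w,w'\in[0,1]^V$ such that
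\begin{gather}
0\le A_t(x,y)-S(x,y)\le\big(\Lambda^{-k}+w(x)+w'(y)\big)\mu_t(y)\quad\text{for all }x,y,\label{eq:s1}\\
w\le\Lambda^{-k}s_t,\qquad\mu_t^T(w's_t)\le\Lambda^{-k}\Phi_t.\label{eq:s2}
\end{gather}
\end{definition}

Thus a sketch may omit small entries. It may also omit a row in which $s_t$ is large, and a set of columns that contributes little to $\mu_t^Ts_t$.

\bigskip\noindent
\fbox{\parbox{0.96\textwidth}{
\textbf{Algorithm 1.} For $t=0,\ldots,T-1$:
\begin{enumerate}
\item Obtain a $1$-sketch $(S,w,w')$ at time $t$ from Lemma~\ref{lem:sketch}.
\item Set $U^{(0)}=0$ and $U^{(i)}=(S+U^{(i-1)}S-J_{\mu_t}/32)_+$ for $1\le i\le m$.
\item Set $z=S\one-U^{(m)}\one+U^{(m)}(S\one)$, \ $c=\min(1,(2-z/16)_+)$, and $U_t=\diag(c)U^{(m)}$.
\item Set $h_t=\max\big(1,\ \min(z,16),\ 16(I+U_t)w\big)$, \ $g_t=\one+16Pw'$, and $\mu_{t+1}=g_th_t\mu_t/4$.
\end{enumerate}
}}
\bigskip

For the analysis, define
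\[
R_t=\diag(h_t)^{-1}(I+U_t),\qquad I-A_{t+1}=R_t(I-A_t)\diag(h_t),\qquad s_{t+1}=s_t/h_t.
\]
Write $R_{[a,t)}=R_{t-1}\cdots R_a$ and $H_{[a,t)}=\diag(h_a\cdots h_{t-1})$. Then
\begin{equation}\label{eq:window}
I-A_t=R_{[a,t)}(I-A_a)H_{[a,t)}.
\end{equation}
Our estimate of $(I-A_0)^{-1}$ will be $H_{[0,T)}R_{[0,T)}$.

Step 2 takes the mass in each row that exceeds a threshold and pushes it forward along $S$. If the resulting total mass $z$ is small, this flattens the row. If it is large, Step 3 cancels the push and Step 4 rescales the row instead.

\subsection{Proof of Main Result}

Lemma~\ref{lem:step} turns a sketch at time $t$ into \eqref{eq:inv} at time $t+1$. Lemmas~\ref{lem:product} and~\ref{lem:sketch} build the sketches at time $t$ using only the conclusions of Lemma~\ref{lem:step} for earlier steps. Together they form an induction on $t$.

\subsubsection{Analysis of One Step}

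\begin{lemma}\label{lem:step}
If \eqref{eq:inv} holds at time $t$ and $(S,w,w')$ is a $1$-sketch, then \eqref{eq:inv} holds at time $t+1$. Moreover, $U_t$ is $O(1)$-tame for $\mu_t$, and
\[
R_t\one\le P\one,\qquad R_ts_t\le Ps_{t+1},\qquad1\le h_t\le16P,\qquad1\le g_t\le17P.
\]
Steps 2--4 take $O(1)$ instructions with parameter $O(1)$.
\end{lemma}

\begin{proof}
The claims about tameness and instructions follow from Proposition~\ref{prop:tame}, since a matrix-vector product is a scaling followed by a row sum. We drop the subscript $t$.

Let $D_i=U^{(i)}-U^{(i-1)}$ and $S^*=S-U^{(m)}+U^{(m)}S$, so that $z=S^*\one$. By induction, $0\le D_1\le S$ and $0\le D_{i+1}\le D_iS$. Also
\begin{equation}\label{eq:star}
S^*=\min\big(S+U^{(m-1)}S,\ J_\mu/32\big)+D_mS.
\end{equation}
Thus $S^*\ge0$, and its kernel is at least $1/32$ on the support of $U^{(m)}$.

Consider a row $x$ with $z(x)\le32$, and let $Q$ be the support of row $x$ of $U^{(m)}$. Then $\mu(Q)\le1024$, and row $x$ of every $D_i$ is supported in $Q$. Since $S\le J_\mu$ is strictly upper triangular,
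\[
(D_i\one)(x)\le\sum_{\substack{y_1<\cdots<y_i\\ y_1,\ldots,y_i\in Q}}\mu(y_1)\cdots\mu(y_i)\le\frac{1024^i}{i!}.
\]
For $i=m$ this is below $1/32$. By \eqref{eq:star}, row $x$ of $S^*$ has kernel at most $1/16$. Summing over $i$, and using $c(x)=0$ when $z(x)>32$, gives
\[
(I+U)\one\le e^{1024}\one\le P\one.
\]
Furthermore, $U\le S+\cdots+S^m$ and $Ss\le s$, so $(I+U)s\le(m+1)s\le Ps$. The four displayed bounds in the lemma follow.

Next put $A'=A_t-U+UA_t$. We have
\[
A'=\big[\diag(\one-c)S+\diag(c)S^*\big]+(I+U)(A_t-S)\ge0.
\]
The bracket has kernel at most $h(x)/16$ in row $x$. Indeed, if $z(x)\le16$ then $c(x)=1$. Otherwise $h(x)\ge16$ and the kernel is at most $1$. By \eqref{eq:s1}, the second term has kernel at most
\[
P/\Lambda+((I+U)w)(x)+Pw'(y)\le\big(1+h(x)+g(y)\big)/16.
\]
Hence $A'(x,y)\le h(x)g(y)\mu(y)/4$, and $A_{t+1}(x,y)=A'(x,y)h(y)/h(x)\le\mu_{t+1}(y)$.

We now check that $h\le s$, which gives $s_{t+1}\ge\one$. Since $(I-S^*)s=(I+U^{(m)})(I-S)s\ge0$, we have $z\le S^*s\le s$. By \eqref{eq:s2}, also $16(I+U)w\le16Ps/\Lambda\le s$.

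Finally, $(I-A_{t+1})s_{t+1}=R_t(I-A_t)s\ge0$, and
\[
\mu_{t+1}^Ts_{t+1}=\tfrac14\mu^T(gs)\le\tfrac14(1+16P/\Lambda)\Phi_t\le\Phi_{t+1}.\qedhere
\]
\end{proof}

In particular, $1/\Lambda\le\mu_{t+1}/\mu_t\le\Lambda$. So all our measures take values in $[\Lambda^{-2T},1]$.

\subsubsection{Building the Sketches}

Below, $1\le k\le2T\le L$.

\begin{lemma}\label{lem:product}
Let $0<t-a\le k$, let $\mu$ be $\mu_a$ or $\mu_t$, and let $\delta=2^{-O(k)}$. Write $H=H_{[a,t)}$ and $R_{[a,t)}=H^{-1}+Y$. From the results of steps $a,\ldots,t-1$, in additional depth $O(k\log L)$, the program can compute the diagonal of $H$ and a $2^{O(k)}$-tame matrix $\tilde Y$, attached to $\mu$, with
\[
Y-\delta J_\mu\le\tilde Y\le Y.
\]
\end{lemma}

\begin{proof}
The measures $\mu_a,\ldots,\mu_t$ agree up to a factor $\Lambda^k$. By Lemma~\ref{lem:step}, $R_i\one\le P\one$ and $\mu_{i+1}^TR_i\le O(1)\mu_i^T$. So every product over a subinterval $[b,e)$ has row and column sums $2^{O(k)}$ with respect to $\mu$. Its off-diagonal part is at most $\sum_{i=b}^{e-1}R_{[i+1,e)}U_i\le2^{O(k)}J_\mu$.

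Transfer all the $h_i$, $g_i$, and $U_i$ to $\mu$. Balanced trees of multiplications give $H$ and the ratios $\mu_i/\mu$. A scaling then recovers each $U_i$ from its transferred version.

Multiply the $R_i$ in a balanced binary tree, storing the diagonal parts as vectors. At an internal node, replace $(D_2+Y_2)(D_1+Y_1)$ by
\[
D_2D_1+\big(D_2Y_1+Y_2D_1+Y_2Y_1-\delta'J_\mu\big)_+,
\]
where $\delta'=2^{-O(k)}$. Each computed product is at most the exact one. So its off-diagonal part is $2^{O(k)}$-tame, by the first paragraph and Proposition~\ref{prop:tame}.

If the two children have exact values $X_1,X_2$ and errors $E_1,E_2\ge0$, the error at their parent is at most $\delta'J_\mu+E_2X_1+X_2E_1$. Unrolling, the error at the root is at most
\[
\sum_{\text{internal nodes }[b,e)}R_{[e,t)}\,(\delta'J_\mu)\,R_{[a,b)}\le2^{O(k)}\delta'J_\mu.
\]
The constant here does not depend on $\delta'$, so a suitable $\delta'$ gives the claim. Any chain has $O(1+\log k)$ instructions of weight $O(k+\log L)$, for a total of $O(k\log L)$.
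\end{proof}

\begin{lemma}\label{lem:sketch}
A $k$-sketch at time $0$ can be computed in depth $O(T+\log L)$. For $t>0$, let $a=\max(0,t-k)$. A $k$-sketch at time $t$ can be computed from a $2k$-sketch at time $a$ and the results of steps $a,\ldots,t-1$, in additional depth $O(k\log L)$.
\end{lemma}

\begin{proof}
Put $\mu=\mu_t$ and $\theta=\Lambda^{-k}/2$. We first find a tame matrix $C$ and nonnegative vectors $\hat w,\hat w'$ that satisfy \eqref{eq:s1} and \eqref{eq:s2} with $\theta$ in place of $\Lambda^{-k}$. We then reduce the tameness bound. At time $0$, take $C=A_0$, which is $\hat n\hat\kappa$-tame, and $\hat w=\hat w'=0$.

\emph{Updating an old sketch.} For $t>0$, let $(S,w,w')$ be the $2k$-sketch at time $a$, and write $R=R_{[a,t)}=H^{-1}+Y$. Put $X=(RS-Y)H$. By \eqref{eq:window},
\[
A_t-X=R(A_a-S)H\ge0.
\]
Define $\hat w=4^kRw$ and $\hat w'=(4P)^kw'$. Since $R\one\le P^k\one$ and $H\mu_a\le4^k\mu$, the kernel of $A_t-X$ is at most
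\[
(4P)^k\Lambda^{-2k}+\hat w(x)+\hat w'(y)\le\theta/2+\hat w(x)+\hat w'(y).
\]
Lemma~\ref{lem:step} also gives $Rs_a\le P^ks_t$ and, entrywise, $\mu s_t\le(17P/4)^k\mu_as_a$. As $\Phi_a\le2^k\Phi_t$, we obtain
\[
\hat w\le(4P)^k\Lambda^{-2k}s_t\le\theta s_t,\qquad
\mu^T(\hat w's_t)\le(34P^2)^k\Lambda^{-2k}\Phi_t\le\theta\Phi_t.
\]

To compute $\hat w$, apply $R_a/P,\ldots,R_{t-1}/P$ to $w$ in turn, transferring to the next measure each time, and rescale at the end. The intermediate vectors lie in $[0,1]^V$, so this takes depth $O(k\log L)$.

Attach $S$ and $w'$ to $\mu$ as in Lemma~\ref{lem:product}, take $\tilde Y$ from that lemma, and compute
\[
C=\Big(\big(H^{-1}S+\tilde YS-\delta J_\mu\big)_+-\tilde Y-\delta J_\mu\Big)_+H.
\]
Then $C\le X_+\le A_t$, and
\[
C\ge X-\delta(J_\mu S+2J_\mu)H\ge X-2^{O(k)}\delta J_\mu.
\]
The constant is independent of $\delta$. Choose $\delta=2^{-O(k)}$ so that $C\ge X-(\theta/2)J_\mu$. Then $C$ is $2^{O(k)}$-tame, and $(C,\hat w,\hat w')$ has the required properties.

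\emph{Removing heavy rows and columns.} Let $f=\min(1,\theta C\one)$ and $f'=\min(1,\theta\col_\mu(C))$. The new sketch is
\[
S_{\rm new}=\diag(\one-f)\,(C-\theta J_\mu)_+\,\diag(\one-f'),\qquad
\min(1,\hat w+f),\qquad\min(1,\hat w'+f').
\]
A nonzero row or column of $S_{\rm new}$ has sum less than $1/\theta$ in $C$, and $C$ has kernel greater than $\theta$ on its support. That support therefore has measure at most $\theta^{-2}=4\Lambda^{2k}$.

Since $C\le J_\mu$, the kernel of $C-S_{\rm new}$ lies between $0$ and $\theta+f(x)+f'(y)$. This gives \eqref{eq:s1}. Capping the two vectors at $1$ is harmless because $A_t\le J_\mu$. For \eqref{eq:s2}, note that
\[
f\le\theta A_ts_t\le\theta s_t,\qquad\mu^T(f's_t)\le\theta\mu^TCs_t\le\theta\mu^Ts_t\le\theta\Phi_t.\qedhere
\]
\end{proof}

\subsubsection{Proof of Approximation}

Let $R=R_{[0,T)}=H^{-1}+Y$ and $H=H_{[0,T)}$. Equation~\eqref{eq:window} gives
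\[
(I-A_0)^{-1}-HR=HA_TH^{-1}(I-A_0)^{-1}\ge0.
\]
The row sums of the right side form the vector $HA_Ts_T$. By \eqref{eq:inv}, $A_Ts_T\le\Phi_T\one$, and the diagonal of $H$ is $s_0/s_T\le\hat\kappa$. So these row sums are at most $\hat\kappa\Phi_T\le\epsilon/2$.

Apply Lemma~\ref{lem:product} with $k=T$, $\mu=\mu_0$, and $\delta=2^{-T-1}$. The last matrix of the program is $H\tilde Y$. For $x\ne y$,
\[
(I-\hat A)^{-1}(x,y)=\sum_{j=1}^M(I-A_0)^{-1}((x,1),(y,j)).
\]
We have $HR=I+HY$, and the copies of $y$ have total measure $\hat\kappa$. So replacing $(I-A_0)^{-1}$ by $H\tilde Y$ in this sum changes it by at most $\epsilon/2+\hat\kappa^2\delta\le3\epsilon/4$. Computing the kernel of $H\tilde Y$ to within $2^{-L}$ adds at most $\hat\kappa2^{-L}\le\epsilon/4$. This gives every entry of $A^r$ to within $\epsilon$.

\subsubsection{Analysis of Space Complexity}

The $1$-sketch at time $t$ uses a $2$-sketch at time $t-1$, which uses a $4$-sketch at time $t-3$, and so on back to time $0$. So only powers of two $k\le2T$ occur. Each $k$-sketch takes $O(k^2)$ instructions, and the whole program has $O(T^3)$ instructions with parameters $2^{O(T)}$. Its structure does not depend on the entries of $A$. Taking $L$ to be a sufficiently large multiple of $\ell$ meets the hypotheses of Theorem~\ref{thm:eval}.

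Let $\Delta(t,k)$ be the depth of the $k$-sketch at time $t$. Let $\Delta(t)$ be the largest depth of a result of steps $0,\ldots,t$. By Lemmas~\ref{lem:step} and~\ref{lem:sketch}, there are $\Delta_0=O(L)$ and $q=O(\log L)$ such that
\begin{gather*}
\Delta(0,k)\le\Delta_0,\qquad\Delta(t)\le\max_{i\le t}\Delta(i,1)+q,\\
\Delta(t,k)\le\max\big\{\Delta((t-k)_+,2k),\ \Delta(t-1)\big\}+kq\qquad(t>0).
\end{gather*}
We claim that $\Delta(t,k)\le\Delta_0+(2t+k)q$. Indeed, by induction on $t$, both terms in the last maximum are at most $\Delta_0+2tq$. The final product adds depth $O(T\log L)$. Hence the program has depth $O(\ell\log\ell)$, and Theorem~\ref{thm:eval} evaluates it in space $O(\ell\log\ell)$. This completes the proof of Theorem~\ref{thm:main}.\qed

\section{Corollaries}

\subsection{\texorpdfstring{$M$}{M}-Matrices}

After scaling by a positive number, a nonsingular $M$-matrix has the form $I-A$, where $A\ge0$ and the largest modulus $\rho(A)$ of an eigenvalue is less than $1$. Let $n$ denote the dimension of $A$.

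\begin{corollary}\label{cor:M}
Suppose $A\ge0$, $\rho(A)<1$, and $\|(I-A)^{-1}\|_\infty\le\kappa$. In deterministic space $O(\ell\log\ell)$, where $\ell=\log(N\kappa/\epsilon)$, one can compute $(I-A)^{-1}$ with entrywise error $\epsilon$. One can also compute a vector $\tilde s>0$ with $(I-A)\tilde s>0$, so that $(I-A)\diag(\tilde s)$ is strictly row diagonally dominant.
\end{corollary}

\begin{proof}
Let $s=(I-A)^{-1}\one$. Then $\one\le s\le\kappa\one$ and $As=s-\one\le(1-1/\kappa)s$. Hence $\|A^j\|_\infty\le\kappa(1-1/\kappa)^j$. The first $r=\lceil\kappa\ln(2\kappa^2/\epsilon)\rceil$ terms of $\sum_jA^j$ give the inverse to within $\epsilon/2$. Compute each to within $\epsilon/(2r)$ by Theorem~\ref{thm:main}.

For the second claim, compute $\tilde s$ within $1/(2\kappa+2)$ of $s$ in each coordinate. Since $\|I-A\|_\infty\le\kappa+1$, we get $(I-A)\tilde s\ge\one/2$.
\end{proof}

Theorem~\ref{thm:main} and the inversion algorithm also apply to a signed matrix $A=A^+-A^-$, with $A^+,A^-\ge0$, if $A^++A^-$ satisfies their hypotheses. Apply them to $\left(\begin{smallmatrix}A^+&A^-\\A^-&A^+\end{smallmatrix}\right)$ and subtract the upper right block of the result from the upper left block.

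\subsection{Perron Eigenvalues and Walk Counts}

\begin{corollary}\label{cor:perron}
Suppose $A\ge0$ is nonzero and $\|A^j\|_\infty\le\kappa\rho(A)^j$ for all $j$. Then a number in $[\rho(A),(1+\epsilon)\rho(A)]$ can be computed in deterministic space $O(\ell\log\ell)$, where $\ell=\log(N\kappa/\epsilon)$.
\end{corollary}

The hypothesis holds whenever $A$ has a positive right eigenvector whose entries differ by a factor of at most $\kappa$. It also holds with $\kappa=n$ for every symmetric nonnegative matrix, however small the entries of its top eigenvector are.

\begin{proof}
Write $\rho=\rho(A)$, so that $\|A\|_\infty/\kappa\le\rho\le\|A\|_\infty$. Try the values $\lambda=i\epsilon\|A\|_\infty/(2\kappa)$ for $i=1,\ldots,\lceil4\kappa/\epsilon\rceil$ in order. For each, run the algorithm of Corollary~\ref{cor:M} on $A/\lambda$ with the bound $3\kappa/\epsilon$. It halts within its space bound whether or not its hypothesis holds. Output the first $\lambda$ for which $\tilde s>0$ and $A\tilde s\le\lambda\tilde s$.

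Passing this test implies $\rho\le\lambda$. Conversely, if $\lambda\ge(1+\epsilon/2)\rho$, then $\|(I-A/\lambda)^{-1}\|_\infty\le\kappa/(1-\rho/\lambda)\le3\kappa/\epsilon$, and the test passes. Consecutive trial values differ by at most $\epsilon\rho/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:graph}]
We may assume $A\ne0$. The first claim is Corollary~\ref{cor:perron} with $\kappa=n$. For the second, compute $\lambda\in[\rho,(1+1/r)\rho]$. There is a nonnegative unit eigenvector $v$ for $\rho$, and $v\le\one$. Hence
\[
\one^T(A/\lambda)^r\one\ge v^T(A/\lambda)^rv\ge1/e.
\]
All powers of $A/\lambda$ have row sums at most $n$. Use Theorem~\ref{thm:main} to compute the entries of $(A/\lambda)^r$ to within $\epsilon/(3n^2)$, add them, and multiply by $\lambda^r$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AJSS} A.~Ahmadinejad, A.~Jambulapati, A.~Saberi, and A.~Sidford. Perron--Frobenius theory in nearly linear time: positive eigenvectors, M-matrices, graph kernels, and other applications. \emph{SODA}, 2019.

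\bibitem{AKM} A.~Ahmadinejad, J.~Kelner, J.~Murtagh, J.~Peebles, A.~Sidford, and S.~Vadhan. High-precision estimation of random walks in small space. \emph{FOCS}, 2020.

\bibitem{AL} E.~Allender and K.-J.~Lange. $\mathrm{RUSPACE}(\log n)\subseteq\mathrm{DSPACE}(\log^2n/\log\log n)$. \emph{Theory of Computing Systems} 31, 1998.

\bibitem{AGHP} N.~Alon, O.~Goldreich, J.~H{\aa}stad, and R.~Peralta. Simple constructions of almost $k$-wise independent random variables. \emph{Random Structures \& Algorithms} 3, 1992.

\bibitem{AE} S.~Apers and R.~Edenhofer. Directed $st$-connectivity with few paths is in quantum logspace. \emph{CCC}, 2025.

\bibitem{CRSW} L.~E.~Celis, O.~Reingold, G.~Segev, and U.~Wieder. Balls and bins: smaller hash families and faster evaluation. \emph{SIAM Journal on Computing} 42, 2013.

\bibitem{FR} B.~Fefferman and Z.~Remscrim. Eliminating intermediate measurements in space-bounded quantum computation. \emph{STOC}, 2021.

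\bibitem{GG} O.~Gabber and Z.~Galil. Explicit constructions of linear-sized superconcentrators. \emph{Journal of Computer and System Sciences} 22, 1981.

\bibitem{HAB} W.~Hesse, E.~Allender, and D.~A.~M.~Barrington. Uniform constant-depth threshold circuits for division and iterated multiplication. \emph{Journal of Computer and System Sciences} 65, 2002.

\bibitem{Hoza} W.~M.~Hoza. Better pseudodistributions and derandomization for space-bounded computation. \emph{RANDOM}, 2021.

\bibitem{LST} C.-H.~Liu, A.~Sidford, and T.-W.~Tu. Near-optimal parallel $M$-matrix scaling. arXiv:2610.22302, 2026.

\bibitem{MG} J.~Misra and D.~Gries. Finding repeated elements. \emph{Science of Computer Programming} 2, 1982.

\bibitem{MRSV} J.~Murtagh, O.~Reingold, A.~Sidford, and S.~Vadhan. Deterministic approximation of random walks in small space. arXiv:1903.06361, 2019.

\bibitem{NN} J.~Naor and M.~Naor. Small-bias probability spaces: efficient constructions and applications. \emph{SIAM Journal on Computing} 22, 1993.

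\bibitem{OpenAI} OpenAI. Exact derandomization of logarithmic space: $\mathsf L=\mathsf{RL}=\mathsf{BPL}$. Preprint, \url{https://github.com/openai/math}, September 2026.

\bibitem{Reingold} O.~Reingold. Undirected connectivity in log-space. \emph{Journal of the ACM} 55, 2008.

\bibitem{RVW} O.~Reingold, S.~Vadhan, and A.~Wigderson. Entropy waves, the zig-zag graph product, and new constant-degree expanders. \emph{Annals of Mathematics} 155, 2002.

\bibitem{RV} E.~Rozenman and S.~Vadhan. Derandomized squaring of graphs. \emph{RANDOM}, 2005.

\bibitem{SZ} M.~Saks and S.~Zhou. $\mathrm{BP_HSPACE}(S)\subseteq\mathrm{DSPACE}(S^{3/2})$. \emph{Journal of Computer and System Sciences} 58, 1999.

\bibitem{TS} A.~Ta-Shma. Inverting well conditioned matrices in quantum logspace. \emph{STOC}, 2013.

\end{thebibliography}

\appendix
\section{Proof of Lemma~\ref{lem:hash}}\label{app:hash}

A distribution on $n$ bits is \emph{$\zeta$-biased} if every nontrivial parity character has expectation at most $\zeta$ in absolute value. Such distributions can be generated from $O(\log(n/\zeta))$ random bits, with each output bit computable in space linear in the seed length \cite{NN,AGHP}. Replacing uniform bits by $\zeta$-biased bits changes the expectation of a function by at most $\zeta$ times the $\ell_1$ norm of its Fourier coefficients.

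Let $p_0=4\lceil\log L\rceil$ and $p_j=2^jp_0$. Set the first $p_0$ bits of every $\psi(v)$ to zero. Block $j\ge1$ consists of positions $p_{j-1}+1,\ldots,\min(p_j,L)$ of all the strings $\psi(v)$. Draw each block from a $2^{-76L}$-biased distribution, independently of the other blocks. There are $O(\log L)$ blocks, each with a seed of $O(L)$ bits.

Fix $b,Q,\sigma$. If $b\le p_0$, then $|Q|\le16L^4$ and there is nothing to prove. Otherwise choose $i$ with $p_{i-1}<b\le p_i$, and note that $2^i\le L$. Let $Q_j$ be the set of $v\in Q$ for which $\psi(v)$ agrees with $\sigma$ in positions $p_j+1,\ldots,b$. In particular, $Q_i=Q$. We show, for $j$ decreasing from $i$ to $0$, that with high probability
\begin{equation}\label{eq:load}
|Q_j|\le2^{p_j+i-j}.
\end{equation}

Fix the blocks after $j$, which determine $Q_j$, and suppose \eqref{eq:load} holds for $j$. Put $p=p_{j-1}$, $\nu=2^{p+i-j}$, and $Z=|Q_{j-1}|$. If block $j$ were uniform, $Z$ would be a sum of independent indicators with mean $\bar Z\le\nu$.

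Choose an even $q$ with $16L\le pq\le18L$. Then $q\le L$, and so $q^2\le2^{p/2}$. Expand $(Z-\bar Z)^q$. Under the uniform distribution, only the terms in which every index that occurs does so at least twice have nonzero expectation. There are at most $q^q$ patterns of equal indices, and each contributes at most $\nu^{q/2}$.

Each indicator has Fourier $\ell_1$ norm $1$. So $(Z-\bar Z)^q$ has Fourier $\ell_1$ norm at most $(2|Q_j|)^q\le2^{4pq}\le2^{72L}$. For the actual distribution, Markov's inequality now gives
\[
\Pr[Z>2\nu]\le(q^2/\nu)^{q/2}+2^{-4L}\le2^{-pq/4}+2^{-4L}\le2\cdot2^{-4L}.
\]
The event $Z\le2\nu$ is \eqref{eq:load} for $j-1$. By a union bound over the blocks, with probability at least $1-2^{-3L}$ we have $|Q_0|\le2^{p_0+i}\le L^6$. The set $Q_0$ contains every $v\in Q$ with $d(v,\sigma)\ge b$.\qed

\end{document}
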